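\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ot}{\tilde{O}}
\newcommand{\lce}{\operatorname{lce}}
\newcommand{\lcp}{\operatorname{lcp}}
\newcommand{\nss}{\mathsf{nss}}
\newcommand{\pss}{\mathsf{pss}}

\title{Construction of Suffix Trees and Lyndon Arrays\\ in Sublogarithmic Parallel Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the parallel time needed to build a suffix tree with near-linear work. On a randomized CRCW PRAM it is $\Theta(\sqrt{\lg n/\lg\lg n})$. Our algorithm performs $O(n)$ work for constant alphabets and $O(n\lg\lg n)$ work for integer alphabets. The matching lower bound is unconditional, and it holds for binary strings and $n\cdot 2^{\sqrt{\lg n}}$ processors. The best previous time bound was $O(\lg n)$. We also show that the Lyndon array is exponentially easier: over integer alphabets, the Lyndon array and all runs can be computed in $O(\lg\lg n)$ time with $O(n)$ work.
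\end{abstract}

\section{Introduction \& Related Work}

Many string algorithms begin by sorting the suffixes of the text. In 1988, Apostolico et al.\ \cite{AILSV} built the suffix tree in $O(\lg n)$ time with $n$ processors on a CRCW PRAM. Later algorithms reduced the work to $O(n)$ for constant alphabets, first in polylogarithmic time \cite{Hariharan,SV} and then, using randomization, in $O(\lg n)$ time \cite{FM}. Simpler constructions go through the suffix array \cite{KSB,SB}. To our knowledge, no construction with near-linear work takes $o(\lg n)$ time. Constant bounds have recently been obtained in other settings, namely for rounds in the MPC model \cite{MPC} and for longest common extensions of a dynamic string \cite{Albert}.

Lower bounds have been missing as well. Writing sorted items into consecutive cells is as hard as parity, and thus takes $\Omega(\lg n/\lg\lg n)$ time \cite{BH}. Hagerup \cite{Hagerup} sorts a set of strings within this time. However, the parity argument says nothing about a linked structure such as the suffix tree. It also fails for \emph{padded} sorting, where the output may contain blank cells \cite{HR}.

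The Lyndon array holds a small part of the suffix order: for each suffix, it locates the next smaller one. This part suffices to find all runs \cite{Bannai,EF}. Bille et al.\ \cite{Bille} compute it in linear time and constant extra space without sorting the suffixes. They ask for a parallel algorithm, and point out that nearest smaller \emph{values} take only $O(\lg\lg n)$ time and $O(n)$ work \cite{BSV}. Even for the Lyndon factorization, the best time bound known to us with near-linear work is $O(\lg n)$ \cite{AC}. Squares can be detected in $O(\lg\lg n)$ time, but with $O(n\lg n)$ work \cite{AB}.

\subsection{Our Contributions}

We construct the suffix tree and the padded suffix and LCP arrays in $O(\sqrt{\lg n/\lg\lg n})$ time. The work is $O(n)$ for constant alphabets and $O(n\lg\lg n)$ for integer alphabets (Theorem~\ref{thm:st}). We prove that this time is optimal (Theorem~\ref{thm:lb}). More generally, with $n\kappa$ processors the optimal time is $\Theta(\theta(n,\kappa))$, where
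\[
\theta(n,\kappa)=\min\left\{\sqrt{\frac{\lg n}{\lg\lg n}},\ \frac{\lg n}{\lg\kappa}\right\},
\]
for every $\kappa$ between a fixed power of $\lg n$ and $n^{1/\lg\lg n}$.

We also compute the Lyndon array and all runs in $O(\lg\lg n)$ time and $O(n)$ work (Theorem~\ref{thm:lyndon}). These are the bounds known for nearest smaller values, which answers the question of \cite{Bille} for integer alphabets. By our lower bound, no algorithm that first sorts the suffixes can attain them.

All our algorithms are randomized and correct with high probability. Like that of \cite{AILSV}, they use an address space of polynomial size. The bound $\sqrt{\lg n/\lg\lg n}$ appeared earlier for a sequential problem, the static dictionary on an $\mathrm{AC}^0$ RAM \cite{AMRT}. We owe to that work the idea of balancing hashing against multiway search, and the use of nested clusters of similar strings as hard inputs.

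Sections~\ref{sec:mark} and~\ref{sec:build} introduce a locally consistent sample of text positions and compute it in doubly logarithmic time. We use it for the Lyndon array in Section~\ref{sec:lyndon} and for the suffix tree in Sections~\ref{sec:sort} and~\ref{sec:work}. Section~\ref{sec:lb} contains the lower bound.

\section{Preliminaries}

Logarithms are binary and intervals are sets of integers. The text $S[1..n]$ is given with one symbol per cell, and its symbols are integers of $O(\lg n)$ bits. Let $N$ be the least power of $64$ that exceeds $n$. We set $S[i]=\$$ for $n<i<N$ and $S[N]=\#$, where $\#<\$$ are smaller than all symbols of the text. Then we extend $S$ to all integer positions with period $N$. The suffix starting at $i$ is $S_i$, and $\prec$ is the lexicographical order. On $[1,n+1]$ this gives the usual suffix order.

The length of the longest common prefix of $X$ and $Y$ is $\lcp(X,Y)$. The \emph{longest common extension (LCE)} of $i$ and $j$ is $\lce(i,j)=\lcp(S_i,S_j)$, and we write $\lce_h(i,j)=\min\{h,\lce(i,j)\}$. Because of $\#$, we have $\lce(i,j)<N$ unless $i\equiv j \pmod N$. We use the periodicity lemma in the following form.

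\begin{lemma}[\cite{FW}]\label{lem:fw}
If a string has a period $p\le t$, then each of its substrings of length at least $2t$ has the same shortest period as the whole string. Hence, if two fragments with periods at most $t$ overlap in at least $2t$ positions, then they and their union have the same shortest period.
\end{lemma}

\subsection{The Lyndon Array \& Sorted Suffixes}

For $i\in[1,n]$, let $\nss[i]$ be the least $j>i$ with $S_j\prec S_i$. Let $\pss[i]$ be the largest $j\in[1,i)$ with $S_j\prec S_i$, or $0$ if there is none. The \emph{Lyndon array} stores the length $\lambda[i]$ of the longest Lyndon word starting at $i$, and it satisfies $\lambda[i]=\nss[i]-i$ \cite{Franek}. A \emph{run} is a fragment of the text that is at least twice as long as its shortest period and cannot be extended with that period.

To \emph{padded-sort} $m$ items is to write them in order into an array of at most $2m$ cells, leaving the other cells blank. Doing so for $S_1,\dots,S_{n+1}$ gives the \emph{padded suffix array}. The \emph{padded LCP array} holds the LCE of each entry with the preceding non-blank entry. In the \emph{suffix tree}, each node stores its parent and its string depth, and each text position points to its leaf.

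\subsection{Parallel Primitives}

We work on the Arbitrary CRCW PRAM, where one of several concurrent writes to a cell succeeds. Words have $O(\lg n)$ bits and support the usual word RAM operations. Processors can draw random words. There are $n^{O(1)}$ cells, initially zero. \emph{Work} is the total number of operations. All algorithmic statements hold \emph{with high probability (whp)}, that is, with probability $1-n^{-\gamma}$ for any constant $\gamma$ of our choice. The notation $\Ot$ hides a factor $\lg^{O(1)}n$.

Suppose that each item carries a word that identifies its \emph{group}. If every item writes its index into the cell addressed by that word, then each group elects a representative in one step. We call this \emph{naming}.

\begin{lemma}\label{lem:const}
The following take $O(1)$ time with $\Ot(1)$ processors per item or query.
\begin{enumerate}
\item[(a)] Given a one-word value for each item, find the minimum of each group, and answer successor and predecessor queries within groups.
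\item[(b)] \emph{Listing:} if a group has at most $r$ items, place them in distinct slots of an array of $\Ot(r)$ slots that belongs to the group.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Each item flags all prefixes of its value in a binary trie for its group. It is the minimum below an ancestor iff no node on the path down from that ancestor has a flagged left sibling. A successor is the least of $O(\lg n)$ such minima. (b) Each item tries a random slot in each of $O(\lg n)$ rows of $2r$ slots, and keeps the first slot that it wins.
\end{proof}

\begin{lemma}\label{lem:known}
On arrays of length $m$, the following take $O(\lg\lg m)$ time and $O(m)$ work.
\begin{enumerate}
\item[(a)] Finding all nearest smaller values by comparisons, and preprocessing for range minimum queries in constant sequential time \cite{BSV}.
\item[(b)] Merging two sorted arrays by comparisons \cite{Kruskal}.
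\item[(c)] \emph{Approximate prefix sums:} given non-negative integers $a_1,\dots,a_m$ of polynomial size, finding integers $0=b_0,\dots,b_m$ with $b_i-b_{i-1}\ge a_i$ and $b_m\le 2\sum_i a_i$ \cite{GZ}.
\end{enumerate}
Exact prefix sums of $m$ integers of $O(\lg m)$ bits take $O(\lg m/\lg\lg m)$ time and $O(m)$ work \cite{CV89}.
\end{lemma}

Part (c) removes surplus blanks from a padded array, and part (a) finds the nearest non-blank entry for every cell. In particular, padded arrays can be merged, by temporarily filling the blanks with copies.

We use Karp--Rabin \emph{fingerprints} \cite{KR} only for substrings of length $\lg^{O(1)}n$. They require prefix computations within overlapping pieces of polylogarithmic length, which take $O(\lg\lg n)$ time and $O(n)$ work. (A prime near $\sqrt n$, found by parallel trial division, suffices if we split symbols into $O(1)$ digits and use $O(1)$ independent evaluation points.) Afterwards one processor obtains a fingerprint in constant time. Whp, different substrings of equal length have different fingerprints.

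The last primitive is proved by standard methods in Appendix~\ref{app:sort}.

\begin{lemma}\label{lem:pad}
Let $\sqrt n\le m=O(n)$. We can stably padded-sort $m$ integers
\begin{enumerate}
\item[(a)] of $\lg^{O(1)}n$ bits in $O(\lg\lg n)$ time and $\Ot(m)$ work,
\item[(b)] of $O(\lg n)$ bits in $O(\lg\lg n)$ time and $O(m\lg\lg n)$ work,
\item[(c)] of $O(\lg\lg n)$ bits in $O(\lg^{1/4}n)$ time and $O(m)$ work.
\end{enumerate}
\end{lemma}

\section{Markings}\label{sec:mark}

Let $q$ be the least power of $64$ with $q\ge\lg^A n$, and let $\tau_0=q^3$. In Sections~\ref{sec:mark} to~\ref{sec:lyndon}, the exponents hidden by $\Ot$ do not depend on the constant $A$. We choose $A$ so large that all bounds $\Ot(n/q)$ in these sections are $O(n)$. A \emph{scale} is a power of $64$ in $[\tau_0,N]$. For a scale $\tau$, the \emph{$\tau$-blocks} are the intervals $(z,z+\tau]$ where $\tau$ divides $z$. A position $i$ is \emph{$\tau$-periodic} if its \emph{window} $S[i-4\tau..i]$ has a period at most $\tau$.

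The following is a one-sided variant of the synchronizing sets of Kempa and Kociumaka \cite{KK}.

\begin{definition}[Marking]
A \emph{$\tau$-marking} is a set $M$ of positions, called \emph{marks}, with these properties.
\begin{description}
\item[Consistency.] If $S[i-32\tau..i]=S[j-32\tau..j]$, then $i\in M\iff j\in M$.
\item[Density.] If $(i-32\tau,i]$ contains no mark, then $i$ is $\tau$-periodic.
\item[Sparsity.] Any $\tau$ consecutive positions contain $O(\lg n)$ marks.
\end{description}
\end{definition}

\begin{lemma}\label{lem:align}
Fix a $\tau$-marking, and let $64\tau\le x=\lce(i,j)<\infty$.
\begin{enumerate}
\item[(a)] For $y\in[32\tau,x)$, the position $i+y$ is a mark iff $j+y$ is a mark.
\item[(b)] For some $y\in(x-32\tau,x]$, at least one of $i+y$ and $j+y$ is a mark.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is consistency. If (b) fails, then the windows of $i+x$ and $j+x$ have periods $p,p'\le\tau$. They agree except in their last symbols. Hence
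\[
S[i+x]=S[i+x-p]=S[j+x-p]=S[j+x-p-p'].
\]
In the same way $S[j+x]=S[i+x-p-p']$. The two right-hand sides are equal, which contradicts the definition of $x$.
\end{proof}

The \emph{jump} of $(i,j)$ is the least $y\ge32\tau$ such that $i+y$ or $j+y$ is a mark. It is \emph{aligned} if both are marks. In the situation of the lemma, the jump is at most $x$ by (b), and it is aligned by (a) if it is less than $x$. This gives:

\begin{corollary}\label{cor:jump}
Let $\lce(i,j)\ge64\tau$ and let $y$ be the jump of $(i,j)$. If it is aligned, then $\lce(i,j)=y+\lce(i+y,j+y)$. Otherwise $\lce(i,j)=y$.
\end{corollary}

\subsection{Computing LCEs with a Marking}

Fingerprints of long strings take too long to compute. If there are only few strings, we can do without them.

\begin{lemma}\label{lem:few}
Let at most $r$ strings of length $L$ be given in an array of $r$ slots. All pairwise LCPs can be computed in $O(1)$ time with $\Ot(L+r^3)$ processors per string.
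\end{lemma}
\begin{proof}
We first decide all equalities among strings of length $L'$, with $\Ot(L'+r^2)$ processors per string. Draw $\lceil L'/r\rceil$ random columns and compare all pairs of strings on them. The \emph{leader} of a string is the first string that agrees with it on these columns. Strings that differ in $d$ columns agree on the sample with probability at most $e^{-d/r}$. So whp every string differs from its leader in $O(r\lg n)$ columns. It finds these by one full comparison and lists them. Two strings are equal iff they have the same leader and agree on all columns in their two lists.

Now cut the strings into at most $r$ segments of length at most $\lceil L/r\rceil$, and apply this test to each segment. Every pair of strings finds its first unequal segment and compares it in full.
\end{proof}

\begin{corollary}\label{cor:few}
Given a scale $\tau$ and $r=\Ot(\tau^{1/6})$ positions, we can compute $\lce_{64\tau}$ for all pairs of them in $O(1)$ time and $\Ot(r\tau/q)$ work.
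\end{corollary}
\begin{proof}
View each $S[i..i+64\tau)$ as a sequence of fingerprints of pieces of length $q$, and apply Lemma~\ref{lem:few}. Each pair then inspects its first unequal piece. The work per position is $\Ot(\tau/q+r^3+rq)$, which is $\Ot(\tau/q)$ because $q\le\tau^{1/3}$.
\end{proof}

\begin{lemma}\label{lem:prepare}
Let $\tau,t$ be scales with $\tau<t\le\tau^{7/6}$, and let a $\tau$-marking be given. We can \emph{prepare} a pair $(a,b)$ of $t$-blocks, possibly equal, in $O(1)$ time and $\Ot(t/q)$ work. Afterwards, for any $i\in a$ and $j\in b$ with $\lce(i,j)\ge64\tau$, we obtain $\lce_{64t}(i,j)$ in $O(1)$ time with $\Ot(1)$ processors.
\end{lemma}
\begin{proof}
There are $r=\Ot(t/\tau)$ marks in the two blocks and the $128t$ positions after each. Apply Corollary~\ref{cor:few} to them. Now let $u,v$ be marks in the blocks or the $64t$ positions after each. For every $y\in[0,64t)$ such that $u+y$ or $v+y$ is a mark, record
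\begin{itemize}
\item the value $y$, if $S[u+y]\ne S[v+y]$, and
\item the value $y+\lce(u+y,v+y)$, if both are marks and this LCE is less than $64\tau$.
\end{itemize}
Each recorded value is the offset of a mismatch between $S_u$ and $S_v$. Moreover, $x=\lce(u,v)$ is recorded whenever $x<64t$. For $x<64\tau$, take $y=0$. Otherwise take $y$ from Lemma~\ref{lem:align}(b). Then either $y=x$, or both positions are marks by part (a) and $x-y<32\tau$. Taking minima therefore yields a table of all $\lce_{64t}(u,v)$ in $\Ot(r^3)$ work.

A query finds the jump of $(i,j)$ by two successor queries. If the jump is at least $64t$, the answer is $64t$. Otherwise it follows from Corollary~\ref{cor:jump} and the table.
\end{proof}

\section{Constructing the Markings}\label{sec:build}

Earlier locally consistent parsings, such as that of \cite{SV}, increase the scale by a constant factor per round. We will go from $\tau$ to $\tau^{7/6}$ in constant time. Let $\tau_{k+1}$ be the largest scale not exceeding $\tau_k^{7/6}$. The \emph{levels} $\tau_0<\tau_1<\dots<\tau_K=N$ satisfy $K=O(\lg\lg n)$.

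\begin{lemma}\label{lem:markings}
In $O(\lg\lg n)$ time and $O(n)$ work we can compute, for every scale $t<N$, a $t$-marking $M_t$. We also obtain the $t$-periodic positions, as one interval per $t$-block, and the shortest periods of their windows.
\end{lemma}

We store each marking in a successor structure and list its marks block by block (Lemma~\ref{lem:const}). The rest of this section proves the lemma.

\subsection{Thinning}

Let $C$ be a set of positions that carry binary labels of a common length $n^{O(1)}$. We call $C$ \emph{proper} if, in every interval $[x,x+t]$ that meets $C$, the least label occurs only once. We thin such a set by combining window minima with deterministic coin tossing \cite{CV86}.

One \emph{round} produces two sets. The set $C^+$ contains every $u\in C$ that has the least label in $[u,u+t]$. If the next element $u'$ of $C^+$ satisfies $u'\le u+t$, then the new label of $u$ is the index, counted from $1$, of the first bit in which the labels of $u$ and $u'$ differ. Otherwise the new label is $0$. The set $C^-$ is defined symmetrically, using $[u-t,u]$ and the previous element. We apply a second round to each of the two sets, and a third round to each of the four results. Let $C^*$ be the union of the eight final sets.

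\begin{lemma}\label{lem:thin}
Let $C$ be proper. Every element of $C$ is within distance $3t$ of $C^*$, and any $t$ consecutive positions contain $O(\lg n)$ elements of $C^*$. Whether $u\in C^*$ depends only on the labels and relative positions of the elements of $C\cap[u-5t,u+5t]$.
\end{lemma}
\begin{proof}
Consider the elements of $C^+$ in an interval $[x,x+t]$. Their old labels increase strictly from left to right. Only the last of them can get the new label $0$. If it does not, then the new labels are the first differing bits of neighbors in an increasing sequence of binary strings. Let $d$ be the least of them. All these strings share $d-1$ bits, so bit $d$ changes only once. Hence $C^+$ is proper, and so is $C^-$.

For $x\in C$, let $u$ have the least label in $[x-t,x+t]$. Then $u\in C^+$ if $u\le x$, and $u\in C^-$ otherwise. Three rounds give the distance $3t$.

The labels have $O(\lg n)$ bits after one round, and take $O(\lg n)$ values after two. In each set selected by the third round, these values are strictly monotone within any $t$ consecutive positions. This bounds the number of elements.

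Finally, a round looks a distance $t$ to select an element, and a distance $2t$ to relabel it. The last round needs no relabeling, so the total is $5t$.
\end{proof}

\subsection{From One Scale to the Next}

For a scale $t\in(\tau_k,\tau_{k+1}]$, put $\tau=\tau_k$. A \emph{candidate} is a position $i$ that is not $t$-periodic and satisfies $i-4t\in M_\tau$. Its label is its window $S[i-4t..i]$, written in binary. For $t=\tau_0$, all positions that are not $t$-periodic are candidates, and the labels are the fingerprints of their windows. If two positions within distance $t$ have equal windows, then they are $t$-periodic. So the set $C$ of candidates is proper.

A \emph{break} is a position $i$ such that $i-1$ is $t$-periodic but $i$ is not. We define
\[
M_t=\{u+5t\mid u\in C^*\}\cup\{i\mid i\text{ is a break}\}.
\]

\paragraph{Consistency.} Whether $i$ is a candidate, and its label, depend only on $S[i-5t..i]$, since $32\tau\le t$. By Lemma~\ref{lem:thin}, whether $i\in M_t$ depends only on $S[i-15t..i]$.

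\paragraph{Sparsity.} Suppose that $i<j\le i+t$ are breaks. By Lemma~\ref{lem:fw}, the union of the windows of $i-1$ and $j-1$ has a period at most $t$. It contains the window of $i$, a contradiction. So breaks are more than $t$ apart. Lemma~\ref{lem:thin} bounds the other marks.

\paragraph{Density.} Suppose that $i$ is not $t$-periodic and $(i-32t,i]$ contains no break. Then no position in this interval is $t$-periodic. We claim that $[i-13t,i-8t]$ contains a candidate. This is clear for $t=\tau_0$. Otherwise let $j=i-12t$. If $[j-5t,j]$ missed $M_\tau$, then all positions in $[j-4t,j]$ would be $\tau$-periodic, and $j$ would be $t$-periodic by Lemma~\ref{lem:fw}. So some $w\in M_\tau$ lies in $[j-5t,j]$, and $w+4t$ is the claimed candidate. Hence $C^*$ meets $[i-16t,i-5t]$, and $M_t$ meets $[i-11t,i]$.

\paragraph{Finding the Periodic Positions.} For a multiple $z$ of $t$, let $p_t(z)$ be the shortest period of $S[z-3t..z]$, provided that it is at most $t$. By Lemma~\ref{lem:fw}, a position in $(z,z+t]$ is $t$-periodic iff $p_t(z)$ exists and is a period of its window. These positions form an interval. Given $p_t(z)$, we find it by extending the period up to $t$ positions in both directions. With fingerprints of pieces of length $q$, this takes $O(1)$ time and $\Ot(t/q)$ work.

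For $t=\tau_0$ we find $p_t(z)$ by testing all $t$ possible values with fingerprints. For larger $t$, suppose that $p=p_t(z)$ exists. If $p\le\tau$, then $p=p_\tau(z)$. If $p>\tau$, then $I=[z-3t+32\tau,z]$ meets $M_\tau$, since otherwise density and Lemma~\ref{lem:fw} would give $p\le\tau$. By consistency, the marks in $I$ repeat with period $p$. The first one, $u$, thus lies among the first $p$ positions of $I$, and $u+p\in I$ is a mark too.

This leaves $\Ot(t/\tau)$ possible values of $p$. Each is tested by one query $\lce_{64t}(z-3t,z-3t+p)$, and we keep the least value that passes. We answer the queries by preparing all pairs of equal or adjacent $t$-blocks and using Corollary~\ref{cor:few} and Lemma~\ref{lem:prepare}.

\paragraph{Time and Work.} For $t=\tau_0$, thinning needs only range minima and nearest elements, so Lemma~\ref{lem:known}(a) gives $O(\lg\lg n)$ time and $O(n)$ work. For larger $t$, each round compares all pairs of elements within distance $t$. The labels of the first round are never written down. They start at marks of $M_\tau$ in equal or adjacent $t$-blocks, so Corollary~\ref{cor:few} and Lemma~\ref{lem:prepare} provide their order and their first differing bit.

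Thus a scale $t>\tau_0$ costs $O(1)$ time and $\Ot(n/q)$ work. We treat all scales in $(\tau_k,\tau_{k+1}]$ simultaneously, for $k=0,\dots,K-1$ in turn. This proves Lemma~\ref{lem:markings}.

\section{Constructing the Lyndon Array}\label{sec:lyndon}

The blocks of \emph{level} $k$ are the $\tau_k$-blocks in $[1,N]$. The blocks of all levels form a tree under inclusion. A pair of level $k\ge1$ is always prepared with respect to $M_{\tau_{k-1}}$.

Suppose that we know $\lce_{64\tau_k}(i,j)$ for some $i\ne j$, and that the pairs of blocks containing $(i,j)$ are prepared on all levels above $k$. Then we obtain $\lce(i,j)$ in $O(1)$ time with $\Ot(1)$ processors. Indeed, if the known value is not yet exact, we run the query of Lemma~\ref{lem:prepare} on all higher levels at once. We take the lowest level $l$ that reports less than $64\tau_l$. By induction, the precondition of the query holds up to this level.

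We cannot prepare all pairs of blocks. As with non-crossing LCE queries \cite{Crochemore}, only a linear number per level are needed. The \emph{minimum} of a block is the least suffix that starts in it.

\begin{definition}[Visible Pairs]
Two blocks $a\le b$ of the same level form a \emph{visible pair} if every block strictly between them has a larger minimum than both $a$ and $b$.
\end{definition}

\begin{lemma}\label{lem:visible}
Level $k$ has at most $3N/\tau_k$ visible pairs, and the parents of a visible pair form a visible pair. The blocks containing $i$ and $\nss[i]$ form a visible pair, and so do those containing $\pss[i]>0$ and $i$.
\end{lemma}
\begin{proof}
A pair $a<b$ is visible iff $b$ is the next block after $a$ with a smaller minimum, or $a$ is the previous such block for $b$. This gives the count. When we pass to the parents, the two minima can only decrease, and the set of positions in between can only shrink. The last claim follows in the same way, by viewing positions as blocks of length one.
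\end{proof}

\subsection{The Lowest Level}

On level $0$ we need $\Theta(n)$ comparisons, so each of them must take constant work.

\begin{lemma}\label{lem:base}
Let $(a,b)$ be a pair of level $0$ whose ancestor pairs are prepared. After $O(\lg\lg n)$ time and $O(\tau_0)$ work, one processor can compute $\lce(i,j)$ in constant time for any distinct $i\in a$ and $j\in b$.
\end{lemma}
\begin{proof}
We assume that every position knows its successor in $M_{\tau_0}$. This is computed once, in $O(n)$ work, by Lemma~\ref{lem:known}(a).

First we support $\lce_{65\tau_0}$. Let $\beta=\lfloor\sqrt{\lg n}\rfloor$, and let $E=O(1)$ be least with $\beta^E>66\tau_0$. Consider the two fragments of length $66\tau_0$ that start with $a$ and $b$. For each $e<E$, name their substrings of length $\beta^e$ by fingerprint. Each name is a position within the fragments, so it has $O(\lg\lg n)$ bits. For each residue modulo $\beta^e$, pack the names of consecutive substrings into words. Then $O(1)$ word operations find the first difference between two sequences of $\beta$ names. For $e=E-1,\dots,0$, a query skips as many equal substrings of length $\beta^e$ as it can within the fragments. It skips fewer than $\beta$ each time.

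It remains to handle $\lce(i,j)\ge65\tau_0$. Let $(i',j')$ be the last pair in $a\times b$ with $j'-i'=j-i$. Then $\lce(i,j)=i'-i+\lce(i',j')$, and $\lce(i',j')\ge64\tau_0$. If the jump of $(i',j')$ is not aligned, then Corollary~\ref{cor:jump} gives the answer.

Only $O(\lg n)$ such last pairs have an aligned jump. To see this, note that $i'$ or $j'$ ends its block, say $i'$. Then the mark $u$ reached from $i'$ is fixed, the mark $v$ reached from $j'$ takes $O(\lg n)$ values, and $j'-i'=v-u$. We precompute the LCEs of these pairs with Corollary~\ref{cor:few} and the prepared ancestors, in $\Ot(\tau_0/q)$ work.
\end{proof}

\subsection{Algorithmic Summary \& Adaptation to Runs}

\paragraph{Step 1: Find the minima.} Compute the markings, and prepare all pairs $(a,a)$ on levels $k\ge1$. Lemmas~\ref{lem:base} and~\ref{lem:known}(a) yield the minima on level $0$. Then, for $k=0,\dots,K-1$, each block of level $k+1$ compares all pairs of minima of its children, using Corollary~\ref{cor:few} with $\tau=\tau_k$.

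\paragraph{Step 2: Find the visible pairs.} Level $K$ has one pair. For $k=K-1,\dots,0$, prepare every visible pair $(a,b)$ of level $k+1$, and compare the minima of the children of $a$ with those of the children of $b$. Each block of level $k$ keeps, on either side, the nearest block that was found to have a smaller minimum. By Lemma~\ref{lem:visible}, the true nearest one has been found, and all ancestor pairs used by the comparisons are prepared. This gives the visible pairs of level $k$.

\paragraph{Step 3: Find the nearest smaller suffixes.} Apply Lemma~\ref{lem:base} to all visible pairs of level $0$. For each pair, compute the nearest smaller values among its at most $2\tau_0$ suffixes. Suppose that $i$ lies in $a$ but $\nss[i]$ does not. Let $b_1<b_2<\cdots$ be the blocks to the right of $a$ that form visible pairs with it. Their minima decrease. So $\nss[i]$ lies in the unique $b_x$ such that $(a,b_x)$ finds a smaller suffix for $i$, while $x=1$ or $(a,b_{x-1})$ finds none. Each pair locates the preceding pair by Lemma~\ref{lem:const}(a). The array $\pss$ is obtained symmetrically.

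\medskip
Each level above $0$ takes $O(1)$ time and $\Ot(n/q)$ work. Level $0$ takes $O(\lg\lg n)$ time and $O(n)$ work.

For runs we use the reduction of Bannai et al.\ \cite{Bannai}, as presented in \cite[Section~3]{EF}. A run with start $s$ and shortest period $p$ is \emph{decreasing} if $S_{s+p}\prec S_s$. In that case exactly one $i\in[s,s+p)$ has $\lambda[i]=p$. Hence we find each decreasing run once by extending every pair $(i,\nss[i])$ to the left and to the right. Lemma~\ref{lem:base} provides the right extensions. For the left extensions we mark the reversed text and prepare the same pairs of blocks. All other runs become decreasing when the order of the alphabet is reversed. This proves our first theorem.

\begin{theorem}\label{thm:lyndon}
For a string of length $n$ over an integer alphabet, the Lyndon array, the arrays $\nss$ and $\pss$, and all runs can be computed whp in $O(\lg\lg n)$ time and $O(n)$ work on a CRCW PRAM.
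\end{theorem}

\section{Sorting the Suffixes}\label{sec:sort}

Prefix doubling handles one length after another. With the markings of all scales at hand, we can handle all lengths at the same time. In this section we ignore polylogarithmic factors in the work. Fix a parameter $\kappa\in[2,n]$.

\emph{Keys} for a family of strings are integers of $\lg^{O(1)}n$ bits that compare exactly as the strings do. We also require that the LCP of two different strings can be read off their keys, in $O(\lg\lg n)$ time and $\Ot(1)$ work. By Lemma~\ref{lem:pad}(a), it suffices to find keys for the suffixes.

\subsection{Keys for Strings of Equal Length}

\begin{lemma}\label{lem:keys}
Keys for $m$ strings of length $L$, where $mL\le n^{O(1)}$, can be computed in $O(\lg\lg n+\theta(n,\kappa))$ time and $\Ot(mL\kappa)$ work.
\end{lemma}

Each string draws a random priority of $O(\lg n)$ bits from $(0,1]$. Whp these are distinct. The \emph{owner} of a prefix is the string of least priority that begins with it. The \emph{pivots} of $X$ are the distinct owners of its prefixes, in order of priority. Equivalently, $Y$ is a pivot of $X$ iff $\lcp(X,Y)>\lcp(X,Y')$ for all $Y'$ of smaller priority. Pivots are thus records in a random order, and whp every string has $O(\lg n)$ of them.

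With $\ell=\lcp(X,Y)$, we define the offset-value code
\[
\operatorname{code}(X,Y)=
\begin{cases}
(-1,\ \ell,\ X[\ell+1]) & \text{if } X\prec Y,\\
(0,\ 0,\ 0) & \text{if } X=Y,\\
(1,\ -\ell,\ X[\ell+1]) & \text{if } X\succ Y.
\end{cases}
\]
The key of $X$ is the sequence of its codes with respect to its pivots, padded to a fixed length.

To see that these are keys, note that all strings have the same first pivot. Let $X\ne X'$ have a common pivot $Y$. If their codes are equal, then they share a prefix of length $\ell+1$, whose owner is the next pivot of both. If their codes differ, then the codes are ordered as $X$ and $X'$ are, and $\lcp(X,X')$ is the smaller of $\lcp(X,Y)$ and $\lcp(X',Y)$.

\paragraph{Proving the Lemma.} We have to find the pivots. We give two methods.

\paragraph{Hashing.} Draw independent random integers $c_1,\dots,c_L$ of $O(\lg n)$ bits. Whp the pairs $(\ell,\sum_{x\le\ell}c_xX[x])$ distinguish all different prefixes $X[1..\ell]$. We split the summands into digits of $\lg L$ bits and compute exact prefix sums. This takes $O(\lg L/\lg\lg L+\lg\lg n)$ time and $\Ot(mL)$ work. The owners are then group minima.

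\paragraph{Multiway Search.} Let $\rho=\lceil(L\kappa)^{1/3}\rceil$. Let $R_0=\emptyset$, and for $j\ge1$ let $R_j$ contain the strings of priority at most $\rho^j/m$. After round $j$, every string knows its pivots in $R_j$. It is finished if one of them equals it.

For an unfinished $X$, let $P$ be its shortest prefix that begins no string of $R_j$. The \emph{group} of $X$ consists of all strings that begin with $P$. For $j\ge1$ it is identified by the last known pivot of $X$ and its code, and for $j=0$ there is only one group. All further pivots of $X$ lie in its group. Call the members of the group that belong to $R_{j+1}$ its \emph{splitters}.

There are at most $mL+1$ prefixes. By Chernoff bounds, whp none of them begins more than $O(\rho\lg n)$ strings of $R_{j+1}$ while beginning no string of $R_j$. So we can list the splitters of each group in $r=\Ot(\rho)$ slots. Since $r^3=\Ot(L\kappa)$, the splitters have enough processors to compute their pairwise LCPs by Lemma~\ref{lem:few}.

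Now each $X$ performs a blind search, as in \cite{FG}. A splitter $Y$ \emph{loses} to a splitter $Y'\ne Y$ if $X$ agrees with $Y'$ at the first mismatch between $Y$ and $Y'$. Some splitter never loses: descend the trie of the splitters, following the symbol of $X$ whenever possible. Also, $\lcp(X,Y)<\lcp(X,Y')$ implies that $Y$ loses to $Y'$. Hence $r^2$ tests find a splitter $Y$ with maximal $\lcp(X,Y)$. One full comparison gives this value, and every other splitter satisfies
\[
\lcp(X,Y')=\min\{\lcp(X,Y),\lcp(Y,Y')\}.
\]
These values determine the pivots of $X$ in $R_{j+1}$. A round takes $O(1)$ time and $\Ot(mL\kappa)$ work, and there are $O(\lg n/\lg(L\kappa))$ rounds.

\medskip
If $\lg L\le\sqrt{\lg n\lg\lg n}$, then hashing takes $O(\sqrt{\lg n/\lg\lg n})$ time. For larger $L$, multiway search does. Multiway search also always takes $O(\lg n/\lg\kappa)$ time. Finally, each string lists its pivots and assembles its key in $O(\lg\lg n)$ time. This proves Lemma~\ref{lem:keys}.

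\subsection{Keys for Suffixes}

For every scale $\tau<N$ in parallel, apply Lemma~\ref{lem:keys} to the strings $X_u=S[u..u+64^2\tau)$ with $u\in M_\tau\cap[1,N]$. By sparsity, their total length is $\Ot(n)$.

For a position $i$, let $u=i+y$ be the first mark with $y\ge32\tau$. If $u-1$ is $\tau$-periodic and its window has shortest period $p$, let $s\in\{-1,0,1\}$ be the sign of $S[u]-S[u-p]$. Otherwise let $s=0$. The \emph{$\tau$-part} of $i$ is
\[
(s,\ -sy,\ y,\ \text{key of }X_u).
\]
Its first two components order periodic suffixes by the direction and the position in which the period ends, as in \cite{KK}.

\begin{lemma}\label{lem:parts}
Let $64\tau\le\lce(i,j)<\infty$. If the $\tau$-parts of $i$ and $j$ are equal, then $\lce(i,j)\ge64^2\tau$. Otherwise they are ordered as $S_i$ and $S_j$ are, and they determine $\lce(i,j)$.
\end{lemma}
\begin{proof}
Let $u=i+y$ and $v=j+y'$ be the two marks, with signs $s$ and $s'$.

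If $y=y'$, then $\lce(i,j)=y+\lce(u,v)$ by Corollary~\ref{cor:jump}. The windows of $u-1$ and $v-1$ are equal. So if $s\ne s'$, then the signs are ordered as $S[u]$ and $S[v]$ are. Everything else follows from the keys of $X_u$ and $X_v$.

If $y<y'$, then $\lce(i,j)=y\ge64\tau$. There is no mark in $[j+32\tau,j+y]$. Hence $j+y-1$ and $j+y$ are $\tau$-periodic, with the same shortest period $p$. The window of $u-1$ equals that of $j+y-1$, and so $S[j+y]=S[u-p]$. It follows that $s=-1$ if $S_i\prec S_j$, and $s=1$ otherwise. In the first case $(-1,y)<(s',-s'y')$, and in the second $(1,-y)>(s',-s'y')$, whatever $s'$ is. The case $y>y'$ is symmetric.
\end{proof}

The key of $S_i$ is $S[i..i+64\tau_0)$, followed by the $\tau$-parts of $i$ in increasing order of $\tau$. Consecutive scales differ by the factor $64$. By induction, Lemma~\ref{lem:parts} applies to the first part in which two keys differ. Different suffixes get different keys because their LCE is less than $N$. We sort the keys with Lemma~\ref{lem:pad}(a).

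\begin{corollary}\label{cor:sort}
The padded suffix and LCP arrays of a string over an integer alphabet can be computed in $O(\lg\lg n+\theta(n,\kappa))$ time and $\Ot(n\kappa)$ work.
\end{corollary}

\section{Achieving Linear Work}\label{sec:work}

Let $\kappa=2$, and let $c$ be a constant such that Corollary~\ref{cor:sort} uses $O(n\lg^c n)$ work. We apply it only to strings of length $O(n/\lg^c n)$. The reduction uses difference covers \cite{KSB} and the odd--even scheme of Farach \cite{Farach}.

\paragraph{Comparing Arbitrary Suffixes.} Let $d\ge\lg^c n$ be the least such power of two, and let $V=d^2$. A position is \emph{sampled} if its residue modulo $V$ is less than $d$ or divisible by $d$. Given $i$ and $j$, write $j-i\equiv\alpha d-\beta\pmod V$ with $0\le\beta<d$, and choose $y\in[0,V)$ with $i+y\equiv\beta$. Then $i+y$ and $j+y$ are both sampled.

For each sampled residue, write down the fingerprints of $S[x..x+V)$ for the positions $x\in[1,N]$ of this residue, in increasing order. Concatenate these sequences into a string $S'$ of length $O(n/d)$. Compute its padded suffix and LCP arrays, and preprocess the latter for range minima. For distinct sampled positions, one range minimum now gives $\lfloor\lce/V\rfloor$, because $\#$ forces a mismatch before either sequence ends. So any LCE reduces to one range minimum and two queries $\lce_V$. Binary search with fingerprints answers these in $O(\lg\lg n)$ sequential time.

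\paragraph{Halving.} Cut $S[1..N]$ into pieces of length $2^e$, and let $S^{(e)}$ be a string of order-preserving names for these pieces. We get $S^{(e+1)}$ by padded-sorting the pairs of symbols of $S^{(e)}$. We stop when $2^e\ge\lg^c n$, and sort the suffixes of $S^{(e)}$ with Corollary~\ref{cor:sort}. This sorts the $S_i$ with $i\equiv1\pmod{2^e}$.

Then we go back down. Suppose that the positions $i\equiv1\pmod{2^{e+1}}$ are sorted. Subtract $2^e$ from each of them, modulo $N$, and stably sort the results by their symbol in $S^{(e)}$. This sorts the positions $i\equiv1+2^e\pmod{2^{e+1}}$. Merge the two arrays using LCE queries, and remove surplus blanks. At the end, one more LCE query per entry gives the LCP array.

With Lemma~\ref{lem:pad}(b), stage $e$ takes $O((\lg\lg n)^2)$ time and $O(2^{-e}n\lg\lg n)$ work. There are $O(\lg\lg n)$ stages, and their total work is $O(n\lg\lg n)$.

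\paragraph{Constant Alphabets.} Here we pack the text into words and take $V=\Theta(\lg n)$. The substrings of length $V$ serve as their own fingerprints. The string $S'$ has length $O(n/\sqrt{\lg n})$, so the algorithm just described processes it in $O(n)$ work. A query $\lce_V$ now takes $O(1)$ word operations, and hence every LCE takes constant time.

While $2^e\le\lg\lg n$, the pieces serve as their own names, and we sort with Lemma~\ref{lem:pad}(c). Each of these $O(\lg\lg\lg n)$ stages takes $O(\lg^{1/4}n)$ time and $O(2^{-e}n)$ work. The other stages take $O(n)$ work in total.

\paragraph{The Suffix Tree.} The tree is the multiway Cartesian tree of the LCP array (see \cite{SB}). Treat blanks as $\infty$, and compute all nearest strictly smaller values. For each finite entry, these delimit the leaf interval of an inner node, whose string depth is that entry. Naming merges entries with the same interval. The parent of a node or leaf belongs to the larger of its two delimiting entries. This takes $O(\lg\lg n)$ time and $O(n)$ work, and completes the construction.

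\begin{theorem}\label{thm:st}
The suffix tree and the padded suffix and LCP arrays of a string of length $n$ can be computed whp in $O(\sqrt{\lg n/\lg\lg n})$ time on a CRCW PRAM. The work is $O(n)$ for constant alphabets and $O(n\lg\lg n)$ for integer alphabets.
\end{theorem}

One exact prefix sum removes the blanks. So the ordinary suffix array takes $O(\lg n/\lg\lg n)$ time with the same work. This matches the parity bound \cite{BH}, since the suffix array of a binary string reveals its number of zeros.

\section{A Matching Lower Bound}\label{sec:lb}

We allow a stronger machine. Memory and word size are unbounded, and among concurrent writers the one of least index succeeds (Priority CRCW). In one step, a processor reads a cell, changes its state arbitrarily, and may write a cell. For $\kappa\in[2,n]$ and a sufficiently small constant $\delta>0$, let
\[
D=4\left\lceil\max\{\lg\kappa,\sqrt{\lg n\lg\lg n}\}\right\rceil,\quad
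L=2^{D/2},\quad
m=\left\lfloor\frac{n}{3L+2}\right\rfloor,\quad
H=\left\lfloor\frac{\delta\lg n}{D}\right\rfloor .
\]
If $H=0$, then $\theta(n,\kappa)=O(1)$ and there is nothing to prove. So assume $H\ge1$. Then $H=\Theta(\theta(n,\kappa))$ and $m\ge\sqrt n$.

\begin{lemma}\label{lem:distinct}
For large $n$, no randomized algorithm with $m2^D$ processors and fewer than $H$ steps decides, with error at most $1/3$, whether $m$ binary strings of length $L$ are distinct.
\end{lemma}

We use random restrictions, as in \cite{BH,AMRT}. To keep equality possible, many strings must receive the \emph{same} restriction. The switching lemma can fail for such correlated restrictions. We will show that it fails rarely, and that each failure can be repaired by giving away a few strings.

\subsection{The Hard Distribution}

A \emph{$p$-restriction} leaves each variable free with probability $p$, and otherwise sets it to a random bit, independently for all variables. A \emph{term} is a conjunction of at most $2D$ literals on distinct variables. A \emph{list} is a sequence of terms. Its \emph{depth} is the least depth of a decision tree that finds the first satisfied term, or reports that there is none.

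\begin{lemma}[Switching Lemma \cite{Hastad}, in the form of {\cite[Lemma~1]{Thapen}}]\label{lem:switch}
For $p<1/9$, a list has depth greater than $D$ after a $p$-restriction with probability at most $(18pD)^D$.
\end{lemma}

The cited lemma bounds the height of the canonical tree of a DNF. This tree evaluates the terms in order, so it does find the first satisfied one. We set
\[
p=\frac{1}{9216\,D},\qquad F=2^{9D},\qquad \varepsilon=2^{-19D},\qquad b=2^{48D},\qquad B=b^H .
\]
Then $(18pD)^D=2^{-9D}$. For small $\delta$ we have $B\le\sqrt m$. We also have $p^H\ge2^{-D/4}$, because $\lg(1/p)=O(\lg\lg n)$ and $D^2\ge\lg n\lg\lg n$.

We build a random tree of partial assignments to $L$ coordinates. At the root all coordinates are free. A node of depth less than $H$ has $b$ children, each obtained by an independent $p$-restriction of its free coordinates. Each of the $B$ nodes of depth $H$ has $W=\lceil m^2/B\rceil$ leaves, each an independent uniform completion to a string.

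A \emph{test} at a node is an event about a restriction of its free coordinates, of one of two kinds.
\begin{enumerate}
\item[(A)] A given list of at most $F$ terms has depth greater than $D$ after the restriction. The list may contain up to $2DF$ other variables, which stay free.
\item[(B)] The restriction makes all literals of a given term true.
\end{enumerate}

\begin{lemma}\label{lem:tree}
There is a tree whose leaves are distinct strings, and in which the following holds for every test at every node of depth less than $H$. The fraction of children that pass the test is within $\varepsilon$ of the probability that a $p$-restriction passes it.
\end{lemma}
\begin{proof}
Up to renaming the other variables, a node has $2^{O(D^2F)}$ tests. By Hoeffding's inequality, a given test deviates by more than $\varepsilon$ with probability at most $2\exp(-2b\varepsilon^2)=2\exp(-2^{10D+1})$. There are at most $n\le2^{D^2}$ inner nodes, so a union bound applies.

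Two given leaves differ in each coordinate independently, with probability at least $p^H/2$. They are equal with probability at most $\exp(-Lp^H/2)\le\exp(-2^{D/4-1})=n^{-\omega(1)}$. There are $O(n^4)$ pairs of leaves.
\end{proof}

Fix such a tree. The input consists of $m$ independent uniformly random leaves. By averaging over the coins, it suffices to consider a deterministic algorithm, which may know the tree.

\subsection{Following the Computation}

We expose the input gradually. For each string we know a node on its path from the root. To \emph{reveal} a string is to expose its leaf, and a string is \emph{live} until then. What we expose will depend only on what was exposed before. Therefore the live strings remain independent, and each is uniform over the leaves below its known node. The \emph{variables} are the bits of live strings that are free at their known nodes.

\begin{lemma}\label{lem:follow}
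For every $s<H$, we can expose the input so that all live strings are known to depth $s$, and the expected number of revealed strings is at most $18sDm2^{-D}$. Moreover, each processor state and each cell after step $s$ is computed, for all assignments to the variables, by a decision tree of depth at most $D$.
\end{lemma}
\begin{proof}
This holds for $s=0$. Assume it for $s-1$.

\emph{Forming lists.} After the read of step $s$, each state has a decision tree of depth at most $2D$. Its branches form a list of at most $4^D$ terms, and each of them determines a write, if there is one. For every cell that some branch writes to, form a list of all these branches in order of processor index. Append the branches of the old tree of the cell. The first satisfied term determines the new content. All other cells keep their trees. In total, the lists have at most
\[
Z=3\cdot m2^D\cdot 8^D=3m2^{4D}
\]
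terms. In particular, there are at most $Z$ lists.

\emph{Descending.} Expose the next node of every live string. Call a list \emph{bad} if its depth is now greater than $D$. At most $Z/F$ lists have more than $F$ terms. Any other list involves at most $2DF$ strings, and each of these moves to an independent uniform child. Replace these moves one at a time by independent $p$-restrictions. When the restrictions of all other strings are fixed, being bad is a test of kind (A). So each replacement changes its probability by at most $\varepsilon$. After all replacements, Lemma~\ref{lem:switch} applies. The expected number of bad lists is therefore at most
\[
Z/F+Z\,(2^{-9D}+2DF\varepsilon)\le3Z\,2^{-9D}.
\]

\emph{Repairing.} Process the bad lists one by one. Take the first term that the exposed bits do not falsify, and reveal the at most $2D$ live strings that occur in it. Repeat until the term is satisfied. The state or cell is then constant.

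Consider one attempt, and a live string that has $j\in[1,2D]$ variables in the term. Its known node has depth $s<H$. By a test of kind (B), its next node alone makes all $j$ literals true with probability at least
\[
\left(\frac{1-p}{2}\right)^j-\varepsilon\ \ge\ 3^{-j}-\varepsilon\ \ge\ 4^{-j}.
\]
The strings are independent, so each attempt succeeds with probability at least $2^{-4D}$, whatever happened before. In expectation, step $s$ thus reveals at most
\[
3Z\,2^{-9D}\cdot2D\,2^{4D}=18Dm2^{-D}
\]
strings. Revealing strings does not increase the depth of any other tree.
\end{proof}

\paragraph{Proving Lemma~\ref{lem:distinct}.} Apply Lemma~\ref{lem:follow} to the last step, and reveal at most $D$ further strings to evaluate the output cell. The answer is now determined, and $o(m)$ strings have been revealed in expectation.

Condition on the depth-$H$ nodes of all strings. Since $B\le\sqrt m$, with probability $1-o(1)$ each such node $\nu$ receives $m_\nu=(1\pm o(1))m/B$ strings. The leaves below these nodes are independent and uniform, and we look at one only when we reveal it. A newly revealed string equals an earlier one with probability at most $m_\nu/W\le2/m$. So with probability $1-o(1)$, only $o(m)$ strings are revealed and they are distinct.

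In this case, let $r_\nu$ be the number of revealed strings below $\nu$. Given everything that has been exposed, all strings are distinct with probability
\[
\prod_\nu\prod_{j=r_\nu}^{m_\nu-1}\left(1-\frac jW\right)=e^{-1/2}\pm o(1).
\]
Here we used $\sum_\nu m_\nu^2/W=1\pm o(1)$ and $\sum_\nu r_\nu^2/W\le(2/m)\sum_\nu r_\nu=o(1)$. Either answer is therefore wrong with probability at least $1-e^{-1/2}-o(1)>1/3$. This proves the lemma.

\subsection{Reduction to Suffix Sorting}

Encode a string $x_1\cdots x_L$ as $11\,0x_10\cdots0x_L0$. Concatenate the $m$ encodings and append zeros up to length $n$. The pattern $11$ occurs only where an encoding starts. Hence the following are equivalent.
\begin{itemize}
\item Two of the strings are equal.
\item Some suffix that starts with an encoding shares $3L+2$ symbols with the next suffix in lexicographical order.
\item The leaf of some such suffix has a parent of string depth at least $3L+2$.
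\end{itemize}
Given the padded suffix array or the suffix tree, we check this in $O(1)$ time with $\Ot(n)$ processors, using Lemma~\ref{lem:const}(a) to skip blanks. Since $n=O(mL)$ and $\kappa\le2^{D/4}$, we have $n\kappa+\Ot(n)\le m2^D$. Lemma~\ref{lem:distinct} now gives the lower bound.

\begin{theorem}\label{thm:lb}
Let $2\le\kappa\le n$. Suppose that a randomized Priority CRCW PRAM with $n\kappa$ processors computes the suffix tree, or the padded suffix array, of every binary string of length $n$ with probability at least $2/3$. Then it takes $\Omega(\theta(n,\kappa))$ time. In particular, it takes $\Omega(\sqrt{\lg n/\lg\lg n})$ time for all $\kappa\le2^{\sqrt{\lg n\lg\lg n}}$.
\end{theorem}

Corollary~\ref{cor:sort}, applied with $\sqrt\kappa$, matches this bound for $\lg^{2c}n\le\kappa\le n^{1/\lg\lg n}$.

\section{Conclusions \& Future Work}

With near-linear work, the randomized parallel time of suffix tree construction is $\Theta(\sqrt{\lg n/\lg\lg n})$. The hard part is to recognize equal substrings among many that lie far apart. The Lyndon array needs comparisons only within a linear number of block pairs per level, and it takes $O(\lg\lg n)$ time.

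Several questions remain. We do not know whether either time bound can be attained deterministically, or whether randomized algorithms can compute the Lyndon array in $o(\lg\lg n)$ time with linear work. We have not tried to minimize the address space. Finally, removing the factor $\lg\lg n$ from the work in Theorem~\ref{thm:st} would require padded sorting of $O(\lg n)$-bit integers with linear work in the same time.

\begin{thebibliography}{99}
\small

\bibitem{Albert} D.~Albert. Longest common extension of a dynamic string in parallel constant time. arXiv:2604.12696, 2026.

\bibitem{AMRT} A.~Andersson, P.~B. Miltersen, S.~Riis, and M.~Thorup. Static dictionaries on $\mathrm{AC}^0$ RAMs: Query time $\Theta(\sqrt{\log n/\log\log n})$ is necessary and sufficient. In \emph{FOCS}, 1996.

\bibitem{AB} A.~Apostolico and D.~Breslauer. An optimal $O(\log\log n)$-time parallel algorithm for detecting all squares in a string. \emph{SIAM J. Comput.}, 25, 1996.

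\bibitem{AC} A.~Apostolico and M.~Crochemore. Fast parallel Lyndon factorization with applications. \emph{Math. Systems Theory}, 28, 1995.

\bibitem{AILSV} A.~Apostolico, C.~Iliopoulos, G.~M. Landau, B.~Schieber, and U.~Vishkin. Parallel construction of a suffix tree with applications. \emph{Algorithmica}, 3, 1988.

\bibitem{Bannai} H.~Bannai, T.~I, S.~Inenaga, Y.~Nakashima, M.~Takeda, and K.~Tsuruta. The ``runs'' theorem. \emph{SIAM J. Comput.}, 46, 2017.

\bibitem{BH} P.~Beame and J.~H{\aa}stad. Optimal bounds for decision problems on the CRCW PRAM. \emph{J. ACM}, 36, 1989.

\bibitem{BSV} O.~Berkman, B.~Schieber, and U.~Vishkin. Optimal doubly logarithmic parallel algorithms based on finding all nearest smaller values. \emph{J. Algorithms}, 14, 1993.

\bibitem{Bhatt} P.~C.~P. Bhatt, K.~Diks, T.~Hagerup, V.~C. Prasad, T.~Radzik, and S.~Saxena. Improved deterministic parallel integer sorting. \emph{Inf. Comput.}, 94, 1991.

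\bibitem{Bille} P.~Bille, J.~Ellert, J.~Fischer, I.~L. G{\o}rtz, F.~Kurpicz, J.~I. Munro, and E.~Rotenberg. Space efficient construction of Lyndon arrays in linear time. In \emph{ICALP}, 2020. arXiv:1911.03542.

\bibitem{CV86} R.~Cole and U.~Vishkin. Deterministic coin tossing with applications to optimal parallel list ranking. \emph{Inf. Control}, 70, 1986.

\bibitem{CV89} R.~Cole and U.~Vishkin. Faster optimal parallel prefix sums and list ranking. \emph{Inf. Comput.}, 81, 1989.

\bibitem{Crochemore} M.~Crochemore, C.~S. Iliopoulos, T.~Kociumaka, R.~Kundu, S.~P. Pissis, J.~Radoszewski, W.~Rytter, and T.~Wale\'n. Near-optimal computation of runs over general alphabet via non-crossing LCE queries. In \emph{SPIRE}, 2016.

\bibitem{EF} J.~Ellert and J.~Fischer. Linear time runs over general ordered alphabets. In \emph{ICALP}, 2021. arXiv:2102.08670.

\bibitem{Farach} M.~Farach. Optimal suffix tree construction with large alphabets. In \emph{FOCS}, 1997.

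\bibitem{FM} M.~Farach and S.~Muthukrishnan. Optimal logarithmic time randomized suffix tree construction. In \emph{ICALP}, 1996.

\bibitem{FG} P.~Ferragina and R.~Grossi. The string B-tree: A new data structure for string search in external memory and its applications. \emph{J. ACM}, 46, 1999.

\bibitem{FW} N.~J. Fine and H.~S. Wilf. Uniqueness theorems for periodic functions. \emph{Proc. Amer. Math. Soc.}, 16, 1965.

\bibitem{Franek} F.~Franek, A.~S.~M.~S. Islam, M.~S. Rahman, and W.~F. Smyth. Algorithms to compute the Lyndon array. In \emph{Prague Stringology Conference}, 2016.

\bibitem{GZ} T.~Goldberg and U.~Zwick. Optimal deterministic approximate parallel prefix sums and their applications. In \emph{ISTCS}, 1995.

\bibitem{Hagerup} T.~Hagerup. Optimal parallel string algorithms: Sorting, merging and computing the minimum. In \emph{STOC}, 1994.

\bibitem{HR} T.~Hagerup and R.~Raman. Waste makes haste: Tight bounds for loose parallel sorting. In \emph{FOCS}, 1992.

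\bibitem{Hariharan} R.~Hariharan. Optimal parallel suffix tree construction. In \emph{STOC}, 1994.

\bibitem{Hastad} J.~H{\aa}stad. Almost optimal lower bounds for small depth circuits. In \emph{STOC}, 1986.

\bibitem{KSB} J.~K\"arkk\"ainen, P.~Sanders, and S.~Burkhardt. Linear work suffix array construction. \emph{J. ACM}, 53, 2006.

\bibitem{KR} R.~M. Karp and M.~O. Rabin. Efficient randomized pattern-matching algorithms. \emph{IBM J. Res. Dev.}, 31, 1987.

\bibitem{KK} D.~Kempa and T.~Kociumaka. String synchronizing sets: Sublinear-time BWT construction and optimal LCE data structure. In \emph{STOC}, 2019.

\bibitem{Kruskal} C.~P. Kruskal. Searching, merging, and sorting in parallel computation. \emph{IEEE Trans. Comput.}, 32, 1983.

\bibitem{SV} S.~C. Sahinalp and U.~Vishkin. Symmetry breaking for suffix tree construction. In \emph{STOC}, 1994.

\bibitem{SB} J.~Shun and G.~E. Blelloch. A simple parallel Cartesian tree algorithm and its application to parallel suffix tree construction. \emph{ACM Trans. Parallel Comput.}, 1, 2014.

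\bibitem{MPC} \emph{Stringology in MPC: Suffix array and applications in $O(1)$ rounds.} arXiv:2612.36423, 2026.

\bibitem{Thapen} N.~Thapen. Notes on switching lemmas. arXiv:2202.05651, 2022.

\end{thebibliography}

\appendix

\section{Padded Sorting of Short Integers}\label{app:sort}

We prove Lemma~\ref{lem:pad}; see \cite{HR} for related bounds. In parts (a) and (b) we first append to each integer its index. This makes the integers distinct and the sort stable.

\paragraph{Part (a).} Let the integers have $w$ bits. Name all their prefixes in $O(\lg w)$ doubling rounds. The prefixes are the nodes of a binary trie. Let $c(v)$ be the number of integers below the node $v$. We first compute integers $c'(v)$ with
\[
c(v)\le c'(v)\le\left(1+\frac1{2w}\right)c(v).
\]
For every $j\in[0,\lceil\lg m\rceil]$, sample each integer with probability $2^{-j}$. Let $Q=w^2\lceil\lg n\rceil^2$. For each $v$ and $j$, try to list the sampled integers below $v$ with capacity $Q$, and count the listed ones in $O(\lg\lg n)$ time. If there are at most $Q$, this gives their exact number. If there are more, then the count exceeds $Q$ or some integer reports that it got no slot.

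Take the least $j$ for which there are at most $Q$. If $j=0$, we know $c(v)$. Otherwise, whp the expected count is at least $Q/4$. By Chernoff bounds, $2^j$ times the count is then within a factor $1\pm1/(6w)$ of $c(v)$. Dividing by $1-1/(6w)$ and rounding down gives $c'(v)$.

Give a node $v$ of depth $d$ the width $(2w-d)\,c'(v)$. This is at least the sum of the widths of its children. Place each integer at the sum of the widths of the left siblings of the nodes on its path. These positions are strictly increasing and bounded by $O(wm)$. Lemma~\ref{lem:known}(c) removes the surplus blanks.

\paragraph{Part (b).} We first link the integers in sorted order, by range reduction as in \cite{Bhatt}. Group them by their upper halves, and let each group elect a representative. The representatives recurse on their upper halves. At the same time, the other members of each group recurse on their lower halves. On return, each group inserts its representative into its list, and the lists are concatenated in the order of the representatives. There are $O(\lg\lg n)$ levels of recursion, each taking $O(1)$ time and $O(m)$ work.

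Now make the first element a \emph{head}, and every other element a head with probability $\lg^{-C}n$, for a large constant $C$. Whp the heads cut the list into segments of polylogarithmic length. So $O(\lg\lg n)$ rounds of pointer jumping give each element its head and its offset. Compact the heads with Lemma~\ref{lem:known}(c), and sort them with part (a) in $O(m)$ work. Approximate prefix sums of the segment lengths assign an interval of the output to each segment.

\paragraph{Part (c).} Perform $O(1)$ passes of radix sort with radix $R=\lceil\lg^{1/4}n\rceil$. In a pass, cut the array into pieces of length $R$. For each piece, one processor counts the occurrences of every digit. Approximate prefix sums over these $O(m)$ counters, ordered by digit and then by piece, assign the output intervals. Each processor then moves its items. A pass takes $O(R)$ time and $O(m)$ work.

\end{document}
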